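\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathtools,enumerate}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{known}{Theorem}
\renewcommand{\theknown}{\Roman{known}}
\newtheorem*{claim*}{Claim}
\newtheorem*{problem*}{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark*}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\KK}{\mathcal{K}}
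\newcommand{\bP}{\mathbf{P}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\e}{\varepsilon}
\DeclarePairedDelimiter\floor{\lfloor}{\rfloor}
\DeclarePairedDelimiter\norm{\lVert}{\rVert}
\DeclarePairedDelimiter\ip{\langle}{\rangle}

\title[Hardy field sequences and nilpotent actions]{Joint ergodicity and limit formulas for Hardy field sequences in nilpotent actions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 37A44; Secondary: 37A30, 28D05, 11B30.}
\keywords{Ergodic averages, joint ergodicity, Hardy fields, nilpotent groups}

\begin{document}

\begin{abstract}
Let $a_1,\dots,a_m$ be Hardy field functions of polynomial growth whose non-trivial linear combinations stay logarithmically away from real polynomials. We prove that $n,\floor{a_1(n)},\dots,\floor{a_m(n)}$ can be replaced by independent variables in every polynomial multiple ergodic average for a nilpotent group of transformations: the $L^2$-limit exists and does not change. The hypothesis is also necessary. For these functions, this extends the joint ergodicity theorem of Tsinas to nilpotent actions of any step. It proves the conjecture of Frantzikinakis on the averages of $T_1^{\floor{n^c}}f_1\cdots T_k^{\floor{n^c}}f_k$ for every $k$, and three conjectures of Tsinas on the sequences $\floor{n^c}^2$. The proof uses neither seminorm estimates nor nilmanifolds.
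\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

Let $T_1,\dots,T_k$ be invertible measure preserving transformations of a probability space $(X,\mu)$. We are concerned with the $L^2$-limit of the multiple ergodic averages
\begin{equation}\label{basic}
\frac1N\sum_{n=1}^N T_1^{\floor{a_1(n)}}f_1\cdots T_k^{\floor{a_k(n)}}f_k,
\end{equation}
where $a_1,\dots,a_k$ are smooth functions such as $t^{3/2}$, $t\log t$ or $t^2+\log^2t$. The limit is known when the transformations commute and the functions are suitably independent. Much less is known when the transformations do not commute, when one function is attached to several transformations, or when the integer parts are combined non-linearly, as in $\floor{n^{3/2}}^2$. We prove one limit formula that covers all three situations.

\subsection{Statement of the problem and main results}

Throughout, $\HH$ is a Hardy field that contains the real polynomials, for example the field of logarithmico-exponential functions. The definitions are recalled in Section~\ref{background}. Our starting point is the following theorem. Tsinas \cite{Ts} proved it for $T_1=\dots=T_k$, and Donoso, Koutsogiannis, Kuca, Sun and Tsinas \cite{DKKST} proved it in general.

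\begin{known}[\cite{Ts,DKKST}]\label{known}
Let $a_1,\dots,a_k\in\HH$ have polynomial growth, and suppose that each non-trivial real linear combination $a$ of them satisfies
\begin{equation}\label{A}\tag{\textbf{A}}
\lim_{t\to+\infty}\frac{|a(t)-p(t)|}{\log t}=+\infty\quad\text{for all }p\in\Q[t].
\end{equation}
If $T_1,\dots,T_k$ commute and $f_1,\dots,f_k\in L^\infty(\mu)$, then the averages \eqref{basic} converge in $L^2(\mu)$ to $\prod_j\E(f_j|\mathcal I(T_j))$, where $\mathcal I(T_j)$ is the $\sigma$-algebra of $T_j$-invariant sets.
\end{known}

A \emph{nilpotent system} $(X,\mu,G)$ is a probability space with a finitely generated nilpotent group $G$ of invertible measure preserving transformations. We identify a transformation $T$ with the operator $Tf=f\circ T$, and products are products of operators. A map $g\colon\Z^d\to G$ is \emph{polynomial} if
\begin{equation}\label{polymap}
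g(z)=S_1^{p_1(z)}\cdots S_l^{p_l(z)}
\end{equation}
for some $S_i\in G$ and $p_i\in\Z[z_1,\dots,z_d]$. This is our main result.

\begin{theorem}\label{main}
Let $a_1,\dots,a_m\in\HH$ have polynomial growth. The following are equivalent.
\begin{enumerate}[\upshape(i)]
\item Each non-trivial real linear combination $a$ of $a_1,\dots,a_m$ satisfies
\begin{equation}\label{B}\tag{\textbf{B}}
\lim_{t\to+\infty}\frac{|a(t)-p(t)|}{\log t}=+\infty\quad\text{for all }p\in\R[t].
\end{equation}
\item For every nilpotent system $(X,\mu,G)$, all polynomial maps $g_1,\dots,g_k\colon\Z^{1+m}\to G$ and all $f_1,\dots,f_k\in L^\infty(\mu)$, the averages
\[
\frac1N\sum_{n=1}^N\ \prod_{j=1}^k g_j\big(n,\floor{a_1(n)},\dots,\floor{a_m(n)}\big)f_j
\]
converge in $L^2(\mu)$ to
\begin{equation}\label{limit}
\lim_{N\to\infty}\frac1{N^{1+m}}\sum_{z\in[N]^{1+m}}\ \prod_{j=1}^k g_j(z)f_j.
\end{equation}
\end{enumerate}
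\end{theorem}

The limit \eqref{limit} exists by the theorem of Walsh \cite{Wa}.

\begin{remark*}
Condition \eqref{B} is stronger than \eqref{A}. It also excludes families in which some combination lies within $O(\log t)$ of a polynomial such as $\sqrt2t^2+t$. Theorem~\ref{main} shows that they must be excluded for (ii) to hold, but it does not recover Theorem~\ref{known} for them. We return to these families in Section~\ref{open}.
\end{remark*}

If each $g_j$ depends on a variable of its own, then the sum in \eqref{limit} factors. The mean ergodic theorem and Weyl's theorem then give the following.

\begin{corollary}\label{joint}
Let $a_1,\dots,a_k\in\HH$ have polynomial growth and satisfy condition \textup{(i)}. Let $T_1,\dots,T_k$ generate a nilpotent group, and let $p_1,\dots,p_k\in\Z[t]$ be non-constant. Then for all $f_1,\dots,f_k\in L^\infty(\mu)$ we have, in $L^2(\mu)$,
\[
\lim_{N\to\infty}\frac1N\sum_{n=1}^N\prod_{j=1}^kT_j^{p_j(\floor{a_j(n)})}f_j=\prod_{j=1}^k\Big(\lim_{N\to\infty}\frac1N\sum_{n=1}^NT_j^{p_j(n)}f_j\Big).
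\]
In particular, the averages \eqref{basic} converge to $\prod_j\E(f_j|\mathcal I(T_j))$. If every $T_j$ is totally ergodic, then the limit is $\prod_j\int f_j\,d\mu$ for all choices of the $p_j$.
\end{corollary}

Thus, under \eqref{B}, Theorem~\ref{known} holds for nilpotent groups of any step. The closest earlier result in this direction is due to Koutsogiannis, Kuca and Sun \cite{KKS}, who treat $2$-step groups and integer polynomials of distinct degrees. The case of one transformation, with $p_j(t)=t^2$ and $a_j(t)=t^{c_j}$ for distinct positive non-integers $c_j$, proves Conjectures 1 and 2 of \cite{Ts}.

At the other extreme, all the $g_j$ may depend on the same variable.

\begin{corollary}\label{corners}
Let $a\in\HH$ have polynomial growth and satisfy \eqref{B}, and let $T_1,\dots,T_k$ generate a nilpotent group. Then for all $f_1,\dots,f_k\in L^\infty(\mu)$ we have, in $L^2(\mu)$,
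\[
\lim_{N\to\infty}\frac1N\sum_{n=1}^NT_1^{\floor{a(n)}}f_1\cdots T_k^{\floor{a(n)}}f_k=\lim_{N\to\infty}\frac1N\sum_{n=1}^NT_1^{n}f_1\cdots T_k^{n}f_k.
\]
\end{corollary}

Frantzikinakis conjectured this for commuting transformations and $a(t)=t^c$, where $c>0$ is not an integer (\cite[Problem 5]{Fr10}, \cite[Problem 29]{Fr16}). He proved it for powers of one transformation \cite{Fr10}. For two commuting transformations, Daskalakis \cite{Da} handled $1<c<23/22$, and Frantzikinakis and Kuca \cite{FK} proved the identity for weak limits whenever $a$ stays logarithmically away from real multiples of integer polynomials. Mean convergence and the case $k\geq3$ are left open in \cite{FK}.

\subsection{Convergence without independence assumptions}

We deduce the implication (i)$\Rightarrow$(ii) from a more general statement. It allows linear combinations that are polynomials, and it uses the weighted averages that Bergelson, Moreira and Richter \cite{BMR} studied for one transformation.

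\begin{theorem}\label{general}
Let $W\in\HH$ satisfy $W(t)\to+\infty$ and $W(t)\ll t$, and let $a_1,\dots,a_m\in\HH$ have polynomial growth. Suppose that, for each real linear combination $a$ of $a_1,\dots,a_m$ and each $p\in\R[t]$, the function $a-p$ either is bounded or dominates $\log W$. Then, for all systems, maps and functions as in Theorem~\ref{main}\textup{(ii)}, the averages
\begin{equation}\label{weighted}
\frac1{W(N)}\sum_{n\leq N}W'(n)\prod_{j=1}^k g_j\big(n,\floor{a_1(n)},\dots,\floor{a_m(n)}\big)f_j
\end{equation}
converge in $L^2(\mu)$. If $a-p$ is unbounded whenever the combination $a$ is non-trivial, then the limit equals \eqref{limit}.
\end{theorem}

The choice $W(t)=t$ gives Ces\`aro averages. Every finite family of functions of polynomial growth in $\HH$ satisfies the first hypothesis for some $W$ (see the remark after Lemma~\ref{decomposition}). When all the $a_i$ are real polynomials, the convergence also follows from the recent theorem of Liu \cite{Liu} on generalized polynomials.

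\subsection{Combinatorial applications}

Together with the nilpotent Szemer\'edi theorem of Leibman \cite{Le}, the limit formula yields multiple recurrence.

\begin{corollary}\label{recurrence}
Let $a_1,\dots,a_m\in\HH$ have polynomial growth, and suppose that $|a(t)-p(t)|\to+\infty$ for each non-trivial real linear combination $a$ of them and each $p\in\R[t]$. Let $(X,\mu,G)$ be a nilpotent system, and let $g_1,\dots,g_k\colon\Z^{1+m}\to G$ be polynomial maps whose exponents in \eqref{polymap} vanish at $0$. If $\mu(A)>0$, then
\[
\int 1_A\cdot\prod_{j=1}^kg_j\big(n,\floor{a_1(n)},\dots,\floor{a_m(n)}\big)1_A\,d\mu>0
\]
for infinitely many $n$. Under condition \textup{(i)} of Theorem~\ref{main}, the Ces\`aro averages of these integrals have a positive limit.
\end{corollary}

Furstenberg's correspondence principle turns this into a statement on dense sets.

\begin{corollary}
Let $a_1,\dots,a_m$ be as in Corollary~\ref{recurrence}, and let $\bp_1,\dots,\bp_k\colon\Z^{1+m}\to\Z^d$ be polynomial maps with integer coefficients that vanish at $0$. For infinitely many $n$, a given subset of $\Z^d$ of positive upper Banach density contains a configuration
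\[
\{v\}\cup\big\{v+\bp_j\big(n,\floor{a_1(n)},\dots,\floor{a_m(n)}\big)\colon 1\leq j\leq k\big\}.
\]
\end{corollary}

For example, sets of integers of positive upper density contain patterns $\{v,v+\floor{n^a}^2,v+\floor{n^b}^2\}$ for all distinct non-integers $a,b>1$. This is Conjecture 3 of \cite{Ts}.

\subsection{Overview of the proof and organization of the paper}

Consider $a(t)=t^{3/2}$. Choose a large integer $n$ at random, and then a random integer $q$ of size about $n^{1/5}$. Put $y_0=a(n)$ and $y_1=a(n+q)-a(n)$. Replacing $n$ by $n+q$ hardly changes the distribution of $(n,q)$, and up to an error $o(1)$ it acts as the unipotent map
\[
U(n,q,y_0,y_1)=(n+q,\ q,\ y_0+y_1,\ y_1).
\]
We show that no multiple correlation can distinguish the random point $(n,q,y_0,y_1)$ from one that is distributed according to an invariant mean on $\Z^2\times\R^2$. For $(n,q,y_1)$ this is plausible, since $y_1$ moves slowly through a long interval. The difficulty is to add the fast coordinate $y_0$.

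Let $F$ be the product of functions that we want to average, and let $D$ be the difference between $F$ and its mean in the variable $y_0$. The average of $D$ is controlled by the average of $\norm{H^{-1}\sum_{h\leq H}D\circ U^h}^2$. This is a combination of correlations of smaller complexity, so by induction we may compute its average with the invariant mean. There we can use a Hilbert space argument: since $y_1$ is a continuous variable, a vector fixed by $U$ is fixed by translations in $y_0$. Hence the bound tends to $0$ as $H\to\infty$. For the induction to close, the class of correlations must be stable under taking means in some of the variables, and it must accommodate integer parts.

Several ingredients come from earlier work. The induction is the PET scheme of Bergelson \cite{Be}, which Leibman \cite{Le} adapted to nilpotent groups. The observation that an averaged function lowers the complexity is central to the proof of Walsh \cite{Wa}, and our parameter spaces play the role of the couplings in Austin's version of it \cite{Au}. The Hilbert space argument is an instance of the Mautner phenomenon. Adding coordinates one group at a time is modelled on Furstenberg's treatment of skew products \cite{Fu}. Hardy sequences are studied along progressions with a long step in \cite{Fr10,Ts}, and through their differences in \cite{BMR}.

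Section~\ref{PET} sets up the class of correlations and the induction. Section~\ref{generic} proves the statement that adds coordinates, Proposition~\ref{lifting}. Section~\ref{proofs} applies it to Hardy sequences. The appendix contains the facts on growth rates that we need.

\subsection{An open problem}\label{open}

If the variable $n$ is removed from Theorem~\ref{main}(ii), then we expect the weaker condition \eqref{A} to suffice. We have not been able to prove this.

\begin{problem*}
Suppose that each non-trivial linear combination of $a_1,\dots,a_m$ satisfies \eqref{A}. Does Theorem~\ref{main}\textup{(ii)} hold for all maps $g_j$ that do not depend on the first variable?
\end{problem*}

For $a(t)=\sqrt2t^2+t$, the second difference with step $q$ equals $2\sqrt2q^2$. It does not move with $n$, so our argument has no slow continuous variable to start from. For Corollary~\ref{joint}, the problem is a real analogue of the conjecture on independent integer polynomials in \cite[Conjecture 1.7]{KKS}.

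\subsection*{Notational conventions}
We put $[N]=\{1,\dots,N\}$ and $e(t)=e^{2\pi it}$. Integer parts $\floor{\cdot}$ and fractional parts $\{\cdot\}$ of vectors are taken coordinatewise. We write $f\prec g$, and say that $g$ \emph{dominates} $f$, if $f/g\to0$. We write $f\ll g$ if $f/g$ is eventually bounded, and $f\asymp g$ if $f\ll g\ll f$. Sums over $n$ start at a point beyond which the functions involved are defined and have the required regularity.

\section{Background material}\label{background}

\subsection{Hardy fields}
A \emph{Hardy field} is a field of germs at $+\infty$ of real functions that is closed under differentiation. Each of its elements is eventually monotone and of constant sign, so the ratio of two non-zero elements has a limit in $[-\infty,+\infty]$. A function $f$ has \emph{polynomial growth} if $f(t)\ll t^l$ for some $l$. It is \emph{strongly non-polynomial} if $t^l\prec f(t)\prec t^{l+1}$ for some integer $l\geq0$. The \emph{growth exponent} of a non-zero $f\in\HH$ is
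\[
\gamma(f)=\lim_{t\to+\infty}\frac{tf'(t)}{f(t)}=\lim_{t\to+\infty}\frac{\log|f(t)|}{\log t}.
\]
The two limits agree by L'Hospital's rule.

\subsection{Nilpotent groups}\label{malcev}
Every finitely generated nilpotent group is a quotient of a finitely generated free nilpotent group, which is torsion-free, and maps of the form \eqref{polymap} lift to it. In Sections~\ref{PET} and~\ref{generic} and in the proof of Theorem~\ref{general}, we therefore fix a finitely generated torsion-free nilpotent group $G$ and a measure preserving action of it on $(X,\mu)$, not necessarily faithful.

Such a group has \emph{Mal'cev coordinates} \cite{Ha}. These form a bijection $(t_1,\dots,t_J)\colon G\to\Z^J$ with two properties. First, multiplication and the map $(g,n)\mapsto g^n$ are given by polynomials with rational coefficients. Second, $G_i=\{t_1=\dots=t_{i-1}=0\}$ is a subgroup on which $t_i$ is a homomorphism. In particular, the maps \eqref{polymap} have polynomial coordinates.

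\subsection{Means}\label{means}
A \emph{mean} on a set $\Omega$ is a positive linear functional $\E_\omega$ on $\ell^\infty(\Omega)$ with $\E_\omega1=1$. Means on $\Omega$ and $\Omega'$ give the iterated mean $\E_{\omega'}\E_\omega$ on $\Omega\times\Omega'$. In general it depends on the order. If $F$ is a bounded function with values in a Hilbert space, then $\E_\omega F(\omega)$ is defined by $\ip{\E_\omega F(\omega),u}=\E_\omega\ip{F(\omega),u}$. A nilpotent group of permutations of a set is amenable, so it preserves some mean. We denote translation invariant means on abelian groups by $\M$ and call them \emph{invariant means}.

We use the mean ergodic theorem in the following form. If a group acts unitarily on a Hilbert space, then the projection of a vector onto the space of fixed vectors lies in the closed convex hull of its orbit. If the group is abelian, then this projection is the average of the orbit under any invariant mean.

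\section{Product functions and the PET induction}\label{PET}

\subsection{Product functions}
Let $\Lambda=\Z^d\times\R^{d'}$, with points $x=(\bn,\by)$. We assign a positive integer degree to each coordinate, and compute the degrees of polynomials accordingly. Let $\UU$ be the set of maps
\[
\alpha(\bn,\by)=(A\bn,A'\by)+b,
\]
with $A$ an integer matrix, $A'$ a real matrix and $b\in\Lambda$, such that $\deg(x_i\circ\alpha-x_i)<\deg x_i$ for every coordinate $x_i$. These maps are unitriangular, and they form a nilpotent group that contains the translations. If $\alpha\in\UU$ and $\deg P\leq\delta$, then $\deg(P\circ\alpha-P)<\delta$.

A \emph{parameter space} is a set $\Omega$ with a mean $\E_\omega$. On the families $u=(u_\omega)_{\omega\in\Omega}$ that are bounded in $L^\infty(\mu)$, consider the semi-inner product
\[
\ip{u,v}=\E_\omega\int u_\omega\overline{v_\omega}\,d\mu.
\]
Let $\LL_\Omega$ be the Hilbert space obtained by factoring out the null vectors and completing. If $\Omega$ is a point, then $\LL_\Omega=L^2(\mu)$.

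An \emph{admissible polynomial} is a function $P(x;\omega)=P^0(\bn;\omega)+\lambda(\by)$, where the $P^0(\cdot\,;\omega)$ are real polynomials of bounded degree and $\lambda$ is a linear form that does not depend on $\omega$. We write $\deg P$ for the largest of the degrees of the $P(\cdot\,;\omega)$.

\begin{definition}
A \emph{product function} on $\Lambda$ is a map $F\colon\Lambda\to\LL_\Omega$ of the form
\begin{equation}\label{product}
F(x)_\omega=\sum_{z\in\Z^r}\phi_\omega\big(\bP(x;\omega)-z\big)\prod_{j=1}^kg_j(z;\omega)f_{j,\omega},
\end{equation}
where $\Omega$ is any parameter space, $k\geq0$, and:
\begin{enumerate}[\upshape(a)]
\item $\bP=(P_1,\dots,P_r)$ consists of admissible polynomials;
\item the \emph{windows} $\phi_\omega\colon\R^r\to\C$ are uniformly Lipschitz and vanish outside a fixed compact set;
\item the \emph{iterates} $g_j\colon\Z^r\times\Omega\to G$ have Mal'cev coordinates that are polynomials in $z$, of degree bounded independently of $\omega$;
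\item the functions $f_{j,\omega}$ are uniformly bounded in $L^\infty(\mu)$.
\end{enumerate}
A \emph{correlation} is a function $x\mapsto\ip{F(x),1}$, where $F$ is a product function. The \emph{derived correlations} of $F$ are the functions
\begin{equation}\label{derived}
x\mapsto\E_{\omega'}\ip[\big]{F(\alpha x+b(\omega')),F(\alpha'x+b'(\omega'))},
\end{equation}
where $\alpha,\alpha'\in\UU$, $\Omega'$ is another parameter space, and $b,b'\colon\Omega'\to\Lambda$ are arbitrary maps.
\end{definition}

The sum over $z$ is a continuous substitute for evaluation at $z=\floor{\bP}$. It has boundedly many non-zero terms. Since the linear forms in $\by$ do not depend on $\omega$, product functions are bounded and uniformly continuous. In any dimension, the window
\[
\rho(t)=\prod_i\max(0,1-|t_i|)
\]
satisfies $\sum_z\rho(t-z)=1$. It shows that $z\mapsto\prod_jg_j(z)f_j$ is a product function on $\Z^d$ for polynomial maps $g_j$. The window $\rho(t)e(t)$ shows that $e(P)$ is a product function for every admissible $P$.

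Complex conjugates and pointwise products of product functions over the same $\Omega$ are product functions, as one sees by concatenating their data. Admissibility is preserved when we compose with a map in $\UU$, translate by a vector that depends on the parameters, or regard some coordinates as parameters. In particular, derived correlations are correlations, with parameter space $\Omega\times\Omega'$.

\subsection{Types}
Given a representation \eqref{product}, we choose integers $\delta_i\geq\max(1,\deg P_i)$ and give the variable $z_i$ the degree $\delta_i$. We regard this choice as part of the representation.

Let $g$ be an iterate that is not identically $1$. Let $i$ be the first index for which $t_i(g)$ is not identically zero, and let $l$ be the largest degree of $t_i(g(\cdot\,;\omega))$ as $\omega$ varies. The \emph{level} of $g$ is $(i,l)$. Its \emph{leading term} is the homogeneous part of degree $l$ of $t_i(g)$, regarded as a function of $z$ and $\omega$. We order the levels by declaring $(i,l)<(i',l')$ if $i>i'$, or if $i=i'$ and $l<l'$. This is a well-ordering. Since $t_i$ is a homomorphism on $G_i$, we have two rules.
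\begin{enumerate}[\upshape(R1)]
\item If $g$ has higher level than $g_1$, then $g_1^{-1}g$ has the level and the leading term of $g$.
\item Suppose that $g$ and $g_1$ have the same level. If their leading terms differ, then $g_1^{-1}g$ has that level and its leading term is their difference. Otherwise $g_1^{-1}g$ is identically $1$ or has lower level.
\end{enumerate}
The \emph{type} of the representation is the function that assigns to each level the number of distinct leading terms among the iterates of that level. We compare two types at the highest level where they differ. Types have finite support, so this is again a well-ordering.

\begin{lemma}\label{reduction}
Let $F$ be given by \eqref{product}, with $k\geq1$ and no iterate identically $1$. Then every derived correlation of $F$ is a finite sum of correlations that have representations of smaller type.
\end{lemma}

\begin{proof}
Consider \eqref{derived}. We suppress the parameters $(\omega,\omega')$ and write
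\[
\bP(\alpha x+b)=\bP(x)+\bR(x)+\bc,\qquad \bP(\alpha'x+b')=\bP(x)+\bR'(x)+\bc',
\]
where $\bR(0)=\bR'(0)=0$ and $\bc,\bc'$ do not depend on $x$. The polynomials $R_i,R_i'$ are admissible and have degree less than $\delta_i$. In particular, they vanish if $\delta_i=1$. For each $i$ with $\delta_i\geq2$, introduce integer variables $\zeta_i,\zeta_i'$ of degree $\delta_i-1$. For the other $i$, put $\zeta_i=\zeta_i'=0$. Then
\[
\sum_{z,\zeta,\zeta'}\rho(\bP-z)\,\rho(\bR-\zeta)\,\rho(\bR'-\zeta')=1.
\]
Insert this sum in \eqref{derived}, inside the means. In the two copies of \eqref{product}, write the summation variables as
\[
\tilde z=z+\zeta+\floor{\bc}+\epsilon,\qquad \tilde z'=z+\zeta'+\floor{\bc'}+\epsilon',\qquad \epsilon,\epsilon'\in\Z^r.
\]
The derived correlation becomes the sum over $\epsilon,\epsilon'$ of
\begin{equation}\label{piece}
\E_{\omega'}\E_\omega\sum_{z,\zeta,\zeta'}\phi^{\epsilon,\epsilon'}(\bP-z,\bR-\zeta,\bR'-\zeta')\int\prod_{j=1}^k g_j(\tilde z)f_j\cdot g_j(\tilde z')\overline{f_j}\,d\mu,
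\end{equation}
where
\[
\phi^{\epsilon,\epsilon'}(t,u,u')=\rho(t)\rho(u)\rho(u')\,\phi(t+u+\{\bc\}-\epsilon)\,\overline{\phi(t+u'+\{\bc'\}-\epsilon')}.
\]
These are windows. They vanish identically unless $(\epsilon,\epsilon')$ lies in a finite set that does not depend on the parameters.

The substitution of $\tilde z$ or $\tilde z'$ for $z$ adds terms of lower degree to each $z_i$. Hence $g_j(\tilde z)$ and $g_j(\tilde z')$ have the same level and leading term as $g_j(z)$. Relabel so that $g_1$ has the lowest level among the $g_j$, and apply $g_1(z)^{-1}$ to the integrand in \eqref{piece}. The integral does not change, and we obtain a correlation with iterates $g_1(z)^{-1}g_j(\tilde z)$ and $g_1(z)^{-1}g_j(\tilde z')$. By (R1), the type is unchanged above the level of $g_1$. By (R2), it decreases by one at that level.
\end{proof}

\subsection{The induction}
We will use the next proposition twice.

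\begin{proposition}\label{induction}
Let $\cS$ be a vector space of bounded functions on $\Lambda$ that contains the constants and is closed under uniform limits. Suppose that, whenever all derived correlations of a product function $F\colon\Lambda\to\LL_\Omega$ belong to $\cS$, we have $\ip{F(\cdot),u}\in\cS$ for every $u\in\LL_\Omega$. Then $\cS$ contains all correlations.
\end{proposition}

\begin{proof}
We first consider the functions
\begin{equation}\label{phase}
C(x)=\E_\omega\,c_\omega\,e(P(x;\omega)),
\end{equation}
where $P$ is admissible and the numbers $c_\omega$ are bounded. If $P$ does not depend on $x$, then $C$ is constant. Otherwise $C=\ip{F(\cdot),\bar c}$ with $F=e(P)$, and the derived correlations of $F$ have the form \eqref{phase} with polynomials of lower degree. By induction on $\deg P$, all the functions \eqref{phase} belong to $\cS$.

We now induct on the type of a representation of a correlation $C$. Suppose that all iterates are identically $1$. Then $C(x)=\E_\omega\psi_\omega(\bP(x;\omega))$, where the $\psi_\omega$ are $\Z^r$-periodic, uniformly bounded and uniformly Lipschitz. Their Fej\'er means converge uniformly, also in $\omega$. So $C$ is a uniform limit of finite sums of functions \eqref{phase}, and $C\in\cS$.

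Otherwise, write $C=\ip{F(\cdot),u}$, where $F$ keeps the factors whose iterate is not identically $1$, and $\bar u$ is the product of the other $f_{j,\omega}$. The representation of $F$ has the same type as that of $C$. By Lemma~\ref{reduction} and the induction hypothesis, the derived correlations of $F$ belong to $\cS$. Hence $C\in\cS$.
\end{proof}

\section{Generic sequences of measures}\label{generic}

\subsection{Uniqueness of the mean}
We start with a form of Walsh's theorem for product functions.

\begin{proposition}\label{unique}
If $F$ is a product function on $\Lambda$, then $\M F$ is the same for all invariant means $\M$ on $\Lambda$. The same holds for correlations.
\end{proposition}

\begin{proof}
Let $\M,\M'$ be invariant means, and let $\cS$ be the space of bounded functions on which they agree. Suppose that the derived correlations of $F$ belong to $\cS$, and put $u=\M F$ and $u'=\M'F$. By invariance,
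\[
\ip{F(x),u}=\M_b\ip{F(x),F(x+b)},
\]
which is a derived correlation. Applying $\M$ and $\M'$ in the variable $x$, we get $\ip{u,u}=\ip{u',u}$. In the same way $\ip{u',u'}=\ip{u,u'}$, so $u=u'$. Thus Proposition~\ref{induction} applies, and $\cS$ contains all correlations. The argument just given therefore applies to every $F$.
\end{proof}

\subsection{Adding coordinates}

\begin{definition}
Let $(\nu_N)$ be a sequence of finitely supported probability measures on $\Lambda$. It is \emph{generic} if $\int F\,d\nu_N\to\M F$ in norm for every product function $F$ on $\Lambda$. It is \emph{asymptotically invariant} under $\alpha\in\UU$ if $\norm{\int(D\circ\alpha-D)\,d\nu_N}\to0$ for every bounded and uniformly continuous function $D$ from $\Lambda$ to a Hilbert space.
\end{definition}

The maps under which a given sequence is asymptotically invariant form a group. The following proposition is the main step of the proof.

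\begin{proposition}\label{lifting}
Split the coordinates of $\Lambda$ into two sets, so that $\Lambda=B\times\Lambda'$. Let $\mathcal A\subset\UU$ be a group of one of the following kinds:
\begin{enumerate}[\upshape(a)]
\item $\mathcal A$ consists of the translations by elements of $B$;
\item $\mathcal A$ is generated by a linear map $U\in\UU$, and $B=(U-I)(\{0\}\times\R^{d'})$.
\end{enumerate}
If $(\nu_N)$ is asymptotically invariant under $\mathcal A$ and its projection to $\Lambda'$ is generic, then $(\nu_N)$ is generic.
\end{proposition}

\begin{proof}
Fix a $\UU$-invariant mean $\M_x$ on $\Lambda$ and an invariant mean $\M_b$ on $B$. For a product function $F\colon\Lambda\to\LL_\Omega$, put
\[
F^B(x)=\M_bF(x+b),\qquad D=F-F^B.
\]
Both functions are bounded and uniformly continuous, and $F^B$ depends only on the component $x'\in\Lambda'$ of $x$.

\smallskip\noindent\emph{Step 1: We have $\int F^B\,d\nu_N\to\M F$.}
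Give $\Omega\times B$ the mean $\M_b\E_\omega$. Then $F'(x')_{(\omega,b)}=F(b,x')_\omega$ defines a product function $F'\colon\Lambda'\to\LL_{\Omega\times B}$. The space $\LL_\Omega$ embeds isometrically in $\LL_{\Omega\times B}$, and $F^B(x')$ is the orthogonal projection of $F'(x')$ onto it. Since the projection of $(\nu_N)$ to $\Lambda'$ is generic, $\int F^B\,d\nu_N$ converges in norm to $\M_{x'}\M_bF(b,x')$. This equals $\M F$ by Proposition~\ref{unique}.

\smallskip\noindent\emph{Step 2: For every $\e>0$, some finite convex combination $D'$ of the functions $D\circ\alpha$, $\alpha\in\mathcal A$, satisfies $\M_x\norm{D'(x)}^2<\e$.}
Let $\KK$ be the Hilbert space obtained from the bounded and uniformly continuous functions $\Lambda\to\LL_\Omega$ and the semi-inner product $\M_x\ip{D_1(x),D_2(x)}$. The group $\UU$ acts unitarily on $\KK$ by composition, and the translations $\tau_\by$ with $\by\in\R^{d'}$ act continuously. By the mean ergodic theorem, it suffices to prove that $D$ is orthogonal to the vectors fixed by $\mathcal A$.

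The function $(x,b)\mapsto\ip{D(x+b),D(x)}$ is a linear combination of four correlations on $\Lambda\times B$, in which the means that define $F^B$ are absorbed in the parameter space. Both $\M_b\M_x$ and $\M_x\M_b$ are invariant means on $\Lambda\times B$. Since $\M_bD(x+b)=0$ for every $x$, Proposition~\ref{unique} gives
\[
\M_b\M_x\ip{D(x+b),D(x)}=\M_x\M_b\ip{D(x+b),D(x)}=0.
\]
The left-hand side is the squared norm of the projection of $D$ onto the vectors of $\KK$ that are fixed by $B$. So $D$ is orthogonal to these vectors, which settles case (a).

In case (b), it remains to show that a vector $v\in\KK$ fixed by $U$ is fixed by $B$. By Bochner's theorem, $\ip{\tau_\by v,v}=\int e(\xi\cdot\by)\,d\sigma(\xi)$ for a finite measure $\sigma$ on $\R^{d'}$. Let $V$ be the restriction of $U$ to $\R^{d'}$. As $v$ is fixed by $U$, we have $\ip{\tau_{V\by}v,v}=\ip{\tau_\by v,v}$. Hence $\sigma$ is invariant under the transpose of $V$. This map is unipotent, so each of its orbits is a polynomial sequence, and is either constant or tends to infinity. By the Poincar\'e recurrence theorem, $\sigma$ is carried by the fixed points. These annihilate $(V-I)\R^{d'}=B$. Therefore $\ip{\tau_\by v,v}=\norm v^2$, that is $\tau_\by v=v$, for all $\by\in B$.

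\smallskip\noindent\emph{Step 3: The induction.}
Let $\cS$ be the space of bounded functions $C$ with $\int C\,d\nu_N\to\M_xC(x)$. Suppose that the derived correlations of $F$ belong to $\cS$, and take $D'$ as in Step 2. The function $\norm{D'(x)}^2$ is a linear combination of the functions $\ip{F_1(\alpha x),F_2(\alpha'x)}$ with $F_1,F_2\in\{F,F^B\}$ and $\alpha,\alpha'\in\mathcal A$. Each of them is a derived correlation of $F$. Using asymptotic invariance and the Cauchy--Schwarz inequality, we obtain
\[
\limsup_{N\to\infty}\norm[\Big]{\int D\,d\nu_N}^2=\limsup_{N\to\infty}\norm[\Big]{\int D'\,d\nu_N}^2\leq\lim_{N\to\infty}\int\norm{D'}^2\,d\nu_N=\M_x\norm{D'(x)}^2<\e.
\]
With Step 1, this proves that $\int F\,d\nu_N\to\M F$ in norm. In particular, Proposition~\ref{induction} applies, and $\cS$ contains all correlations. So the assumption made on $F$ in this step always holds, and $(\nu_N)$ is generic.
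\end{proof}

\begin{remark*}
On the trivial group every sequence is generic. Case (a) with $B=\Lambda=\Z^d$ thus shows that the uniform measures on $[N]^d$ are generic, which recovers Walsh's theorem. It also identifies \eqref{limit} with $\M_z\prod_jg_j(z)f_j$, for any invariant mean on $\Z^{1+m}$.
\end{remark*}

\section{Proofs of the main results}\label{proofs}

Steps 1 to 4 prove Theorem~\ref{general}. We write $\ba=(a_1,\dots,a_m)$.

\subsection{Step 1: Separating the polynomial part}
By Lemma~\ref{decomposition},
\begin{equation}\label{split}
\ba(t)=\bp(t)+L\bb(t)+o(1),
\end{equation}
where $\bp$ is a vector of real polynomials, $L$ is a real matrix, and $\bb=(b_1,\dots,b_r)$ consists of positive, strongly non-polynomial functions with distinct growth rates. Each $b_i$ is an unbounded function of the form $a-p$, so $b_i\succ\log W$. Under the last hypothesis of Theorem~\ref{general}, the rows of $L$ are linearly independent, so $L$ maps onto $\R^m$.

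Call an index $l$ \emph{rational} if the $l$-th row of $L$ vanishes and $p_l-p_l(0)\in\Q[t]$. Then $p_l(n)$ takes finitely many values modulo $1$. Add to both $a_l$ and $p_l$ a small constant, negative if $a_l-p_l$ is eventually negative and positive otherwise. This does not change $\floor{a_l(n)}$ for large $n$. So we may assume that $p_l(n)$ stays at a positive distance from $\Z$ for every rational index $l$.

\subsection{Step 2: Differences with a long step}
Put $\gamma_i=\gamma(b_i)\geq0$. Choose $\kappa\in(0,1)$ such that no non-zero number among the $\gamma_i$ and the $\gamma_i-\gamma_{i'}$ is an integer multiple of $\kappa$. Write
\[
\gamma_i=d_i\kappa+\eta_i,\qquad d_i=\floor{\gamma_i/\kappa},\qquad 0\leq\eta_i<\kappa.
\]
Then $\eta_i=0$ only if $\gamma_i=0$, and $\eta_i=\eta_{i'}$ only if $\gamma_i=\gamma_{i'}$.

For each $N$, choose an integer $n\leq N$ with probability proportional to $W'(n)$. Let $M$ be the power of $2$ with $M<n\leq2M$, put $Q=\floor{M^{1-\kappa}}$, and choose an integer $q\in(Q,2Q]$ uniformly. By Lemma~\ref{growth}, $W'$ has a finite growth exponent, and the total weight is $(1+o(1))W(N)$. Hence $M\to\infty$ in probability as $N\to\infty$.

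With $\Delta_qf(t)=f(t+q)-f(t)$, let $\nu_N$ be the distribution of the point
\[
x(n,q)=\big(n,\ q,\ (\Delta_q^jb_i(n))_{1\leq i\leq r,\ 0\leq j\leq d_i}\big)\in\Lambda=\Z^2\times\R^{d'}.
\]
We denote the coordinates of $\Lambda$ by $n,q,y_{i,j}$ and give them the degrees $2,\ 1,\ d_i-j+1$. We also write $s_i=y_{i,d_i}$ and $s_i(t,q)=\Delta_q^{d_i}b_i(t)$.

By the mean value theorem, $\Delta_q^jf(t)=q^jf^{(j)}(t')$ for some $t'\in[t,t+jq]$. Lemma~\ref{growth} now gives, as $M\to\infty$ and uniformly for $t\in[M/2,3M]$ and $q\in(Q,2Q]$,
\begin{gather}
|\Delta_q^{d_i+1}b_i(t)|=M^{\eta_i-\kappa+o(1)}\to0,\label{small}\\
\partial_ts_i(t,q)=(1+o(1))\,q^{d_i}b_i^{(d_i+1)}(t)\asymp v_i,\quad\text{where } v_i=Q^{d_i}|b_i^{(d_i+1)}(M)|=M^{\eta_i-1+o(1)}.\label{speed}
\end{gather}
The speeds $v_i$ tend to $0$, and they have distinct growth rates. Indeed, this is clear if $\eta_i\neq\eta_{i'}$. Otherwise $d_i=d_{i'}$, and it follows from Lemma~\ref{growth}(iii). We relabel so that $v_1\prec\dots\prec v_r$.

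If $\gamma_i>0$, then $Mv_i\to\infty$. If $\gamma_i=0$, then $d_i=0$ and $v_i=|b_i'(M)|$, so $Mv_i\to\infty$ unless $b_i\ll\log t$, in which case $Mv_i$ is bounded. Hence there is $r_0\geq0$ such that $Mv_i\to\infty$ for $i>r_0$, while $s_i(t,q)=b_i(t)\ll\log t$ for $i\leq r_0$. For Ces\`aro averages, $r_0=0$.

\subsection{Step 3: The sequence $(\nu_N)$ is generic}
We obtain asymptotic invariance by shifting $n$.

\begin{claim*}
Divide each interval $(M,2M]$ into blocks of equal length $\ell_M=o(M)$. Let $h=h(n,q)$ be an integer that depends only on $q$ and on the block containing $n$, with $\max|h|=o(\ell_M)$. Then, for each bounded function $\psi$ with values in a Hilbert space, the expectation of $\psi(n+h,q)-\psi(n,q)$ tends to $0$ as $N\to\infty$.
\end{claim*}

\begin{proof}
On a block, the weights $W'(n)$ agree up to a factor $1+o(1)$, and the distribution of $q$ does not depend on $n$. So the conditional expectation on a complete block is $o(1)$ as $M\to\infty$. The last block may be incomplete, but its weight is $o(NW'(N))=o(W(N))$.
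\end{proof}

Consider the chain of coordinate projections
\begin{multline*}
(n,q,\by)\xrightarrow{(1)}(n,q,s_1,\dots,s_r)\xrightarrow{(2)}(q,s_1,\dots,s_r)\xrightarrow{(3)}\cdots\xrightarrow{(3)}(q,s_1,\dots,s_{r_0})\\
\xrightarrow{(4)}(s_1,\dots,s_{r_0})\xrightarrow{(5)}\cdots\xrightarrow{(5)}0,
\end{multline*}
in which each arrow (3) or (5) deletes the last coordinate. We check that, at the source of every arrow, the image of $(\nu_N)$ has the asymptotic invariance required in Proposition~\ref{lifting}. Applying that proposition from the end of the chain to its beginning then shows that $(\nu_N)$ is generic.

\smallskip
(1) Define $U\in\UU$ by
\[
U\big(n,q,(y_{i,j})\big)=\big(n+q,\ q,\ (y_{i,j}+y_{i,j+1})\big),\qquad\text{where } y_{i,d_i+1}=0.
\]
The space $(U-I)(\{0\}\times\R^{d'})$ is spanned by the coordinates $y_{i,j}$ with $j<d_i$, which are the ones deleted. By \eqref{small}, we have $x(n+q,q)=Ux(n,q)+o(1)$. The claim, with $h=q$ and $Q\prec\ell_M\prec M$, gives asymptotic invariance under $U$. This is case (b) of Proposition~\ref{lifting}. All the other arrows use case (a).

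\smallskip
(2) Take $h=1$ and $1\prec\ell_M\prec M$. By \eqref{speed}, the shift increases $n$ by $1$ and changes each $s_i$ by $o(1)$.

\smallskip
(3) Suppose that $s_i$ is deleted, where $i>r_0$, and fix $u\in\R$. Choose $\ell_M$ with $1/v_i\prec\ell_M\prec M$. On the block with left endpoint $t_0$, put
\[
h=\floor[\big]{u/\big(q^{d_i}b_i^{(d_i+1)}(t_0)\big)}=O(1/v_i).
\]
By \eqref{speed} and Lemma~\ref{growth}(i), we have $s_i(n+h,q)=s_i(n,q)+u+o(1)$. For $i'<i$, the coordinate $s_{i'}$ changes by $O(v_{i'}/v_i)=o(1)$. The claim gives asymptotic invariance under translation of $s_i$ by $u$.

\smallskip
(4) The coordinates $s_1,\dots,s_{r_0}$ do not depend on $q$. Given $n$, the variable $q$ is uniform on an interval whose length tends to infinity. This gives asymptotic invariance under translations of $q$.

\smallskip
(5) Suppose that $s_i$ is deleted, where $i\leq r_0$. The point under consideration is $(b_1(n),\dots,b_i(n))$. The derivatives of these functions tend to $0$, so we may replace $n$ by a real variable $t\leq N$ with density proportional to $W'(t)$. The variable $s=b_i(t)$ is then supported on an interval, where its density is
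\[
(1+o(1))\,\frac{W'(t)}{b_i'(t)\,W(N)},
\]
the first factor being a normalizing constant. This density is monotone, because $W'/b_i'\in\HH$. Its maximum tends to $0$, because $\log W\prec b_i$ implies $W'/b_i'\prec W$ by L'Hospital's rule. Hence, for fixed $u\in\R$, the total variation distance between the distributions of $s$ and $s+u$ tends to $0$. For $i'<i$, the derivative of $b_{i'}(t)$ with respect to $s$ is $b_{i'}'(t)/b_i'(t)\to0$. So the passage from $s$ to $s+u$ changes the other coordinates by $o(1)$, as required.

\subsection{Step 4: Restoring the integer parts}
Assume that $\norm{f_j}_\infty\leq1$, and put
\[
\Phi(z)=\prod_{j=1}^kg_j(z)f_j,\qquad \bP(x)=\big(n+\tfrac12,\ \bp(n)+L\by_0\big),\qquad\by_0=(y_{1,0},\dots,y_{r,0}).
\]
The components of $\bP$ are admissible, and $\bP(x(n,q))=(n+\frac12,\ba(n))+o(1)$ by \eqref{split}. For small $\e>0$, let $\phi_\e\colon\R^{1+m}\to[0,1]$ be a Lipschitz function that equals $1$ on $[2\e,1-2\e]^{1+m}$ and vanishes outside $[\e,1-\e]^{1+m}$. Define
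\[
F_\e(x)=\sum_z\phi_\e(\bP(x)-z)\Phi(z),\qquad\chi_\e(x)=1-\sum_z\phi_\e(\bP(x)-z).
\]
Both $F_\e$ and $1-\chi_\e$ are product functions whose parameter space is a point. For all $x$, and for all large $n$, we have
\begin{equation}\label{approx}
\norm{F_\e(x)-\Phi(\floor{\bP(x)})}\leq\chi_\e(x),\qquad\norm{F_\e(x(n,q))-\Phi(n,\floor{\ba(n)})}\leq\chi_\e(x(n,q)).
\end{equation}

Choose the invariant mean $\M=\M_n\M_q\M_\by$ on $\Lambda$, where $\M_n$ extends the Ces\`aro limit. We claim that $\M\chi_\e=O(\e)$. The function $\chi_\e$ vanishes unless some component of $\bp(n)+L\by_0$ is within $2\e$ of an integer. For a rational index this never happens when $\e$ is small. If the corresponding row of $L$ is non-zero, then it happens on a set of mean $O(\e)$, by translation invariance in $\by$. In the remaining case, $p_l$ has an irrational non-constant coefficient, and the same bound follows from Weyl's theorem.

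By Step 3, $\int F_\e\,d\nu_N\to\M F_\e$ in $L^2(\mu)$ and $\int\chi_\e\,d\nu_N\to\M\chi_\e$. Using \eqref{approx} and letting $\e\to0$, we conclude that the averages \eqref{weighted} converge in $L^2(\mu)$ to
\[
\M_n\M_\by\,\Phi\big(n,\floor{\bp(n)+L\by_0}\big).
\]

Suppose finally that $L$ maps onto $\R^m$. For each fixed $n$, a translation of $\by_0$ removes $\bp(n)$ from the inner mean. The functional $\psi\mapsto\M_n\M_\by\psi(n,\floor{L\by_0})$ is an invariant mean on $\Z^{1+m}$. By the remark after Proposition~\ref{lifting}, the limit equals \eqref{limit}. This proves Theorem~\ref{general}.\qed

\subsection{Finishing the proofs}

\begin{proof}[Proof of Theorem~\ref{main}]
The implication (i)$\Rightarrow$(ii) is Theorem~\ref{general} with $W(t)=t$. Suppose that (i) fails. Then $c\cdot\ba=p+b$ for some non-zero $c\in\R^m$, some $p\in\R[t]$ and some $b\in\HH$ with $b\ll\log t$. Let $\lambda>0$ be small, so that $\lambda c\notin\Z^m$. Using rotations of $\R/\Z$ and the function $f(x)=e(x)$, we find a polynomial map $g$ with
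\[
g(n,y)f=e\big(\lambda c\cdot y-\lambda p(n)\big)f.
\]
For this map the limit \eqref{limit} is $0$. On the other hand, $b'(t)\ll1/t$ by Lemma~\ref{growth}(iv). For $N<n\leq2N$ we therefore have
\[
\lambda c\cdot\floor{\ba(n)}-\lambda p(n)=\lambda b(N)+O(\lambda),
\]
with a constant independent of $N$ and $\lambda$. If $\lambda$ is small enough, then the average of $g(n,\floor{\ba(n)})f$ over $(N,2N]$ has norm at least $1/2$ for all large $N$. So (ii) fails.
\end{proof}

For Corollary~\ref{recurrence} we use the following theorem.

\begin{known}[\cite{Le}]\label{leibman}
Let $(X,\mu,G)$ be a nilpotent system, and let $g_1,\dots,g_k\colon\Z\to G$ be polynomial maps whose exponents vanish at $0$. If $\mu(A)>0$, then $\int1_A\prod_jg_j(n)1_A\,d\mu>0$ for some $n\geq1$.
\end{known}

\begin{proof}[Proof of Corollary~\ref{recurrence}]
Put $d=1+m$ and $C(z)=\int1_A\prod_jg_j(z)1_A\,d\mu\geq0$. Both hypotheses of Theorem~\ref{general} hold for a suitable $W$, and for $W(t)=t$ under condition (i). So it suffices to prove that the averages of $C$ over $[N]^d$ have a positive limit.

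Let $\Gamma$ be the group of maps $\Z^d\to G$ generated by the maps $z\mapsto S^{p(z)}$, where $S$ is an element that occurs in the expression \eqref{polymap} for some $g_j$ and $p$ is a homogeneous part of its exponent. This group is finitely generated and nilpotent. Each map $n\mapsto g_j(n\,\cdot)$ from $\Z$ to $\Gamma$ is polynomial, with exponents that vanish at $0$.

Choose $z\in[N]^d$ and $x\in X$ at random, and consider the distribution of $\big((\theta(z)1_A)(x)\big)_{\theta\in\Gamma}$ in $\{0,1\}^\Gamma$. It is invariant under left translations of $\Gamma$, and so is any weak$^*$ limit point as $N\to\infty$. Apply Theorem~\ref{leibman} to such a limit and to the set where the coordinate at the identity equals $1$. This set has measure $\mu(A)$. We obtain $n\geq1$ such that the averages of $C(nz)$ over $z\in[N]^d$ have a positive upper limit. The average of $C$ over $[nN]^d$ is at least $n^{-d}$ times that average, and the result follows.
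\end{proof}

\appendix
\section{Growth rates in Hardy fields}

The facts below are standard. We include their short proofs.

\begin{lemma}\label{growth}
Let $f,g\in\HH$, with $f\neq0$.
\begin{enumerate}[\upshape(i)]
\item Suppose that $\gamma(f)$ is finite. As $t,t'\to+\infty$, we have $f(t')\asymp f(t)$ if $t'\asymp t$, and $f(t')/f(t)\to1$ if $t'/t\to1$.
\item If $\gamma(f)$ is finite and $f$ tends to $0$ or $\pm\infty$, then $\gamma(f')=\gamma(f)-1$.
\item If $f$ is strongly non-polynomial, then $\gamma(f^{(j)})=\gamma(f)-j$ for all $j\geq0$. If also $g\prec f$, then $g^{(j)}\prec f^{(j)}$.
\item The functions $tg'(t)$ and $g(t)/\log t$ have the same limit in $[-\infty,+\infty]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows by integrating $f'/f\ll1/t$. Part (ii) is clear from the definition if $\gamma(f)\neq0$. If $\gamma(f)=0$, then $f'\prec f/t$, so $\gamma(f')\leq-1$. A strict inequality would give $f(t)=c+O(t^{-\delta})$ with $\delta>0$. Then $c=0$ and $\gamma(f)<0$, a contradiction.

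If a derivative $f^{(j)}$ has a finite non-zero limit, then $f(t)\asymp t^j$. So all derivatives of a strongly non-polynomial function tend to $0$ or $\pm\infty$, and (iii) follows from (ii) and L'Hospital's rule. Part (iv) is L'Hospital's rule again.
\end{proof}

The next lemma is a variant of \cite[Lemma A.3]{Ri}.

\begin{lemma}\label{decomposition}
Let $a_1,\dots,a_m\in\HH$ have polynomial growth. The span of $a_1,\dots,a_m$ and $\R[t]$ contains positive, strongly non-polynomial functions $b_1\prec\dots\prec b_r$, where $r\geq0$, with the following property. Each $a_l$ is the sum of a real polynomial, a linear combination of $b_1,\dots,b_r$, and a function in $\HH$ that tends to $0$.
\end{lemma}

\begin{proof}
Choose $K$ with $a_l(t)\ll t^K$ for all $l$. We extend $1,t,\dots,t^K$ to a basis, with distinct growth rates, of the span of these monomials and the $a_l$. Take a function outside the span of those already chosen. If it has the same growth rate as one of them, subtract a multiple of that one so that its growth rate decreases. After finitely many steps its growth rate is new, and we add it to the list.

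Each function added either tends to $0$ or is strongly non-polynomial. Those of the second kind, with suitable signs, are the $b_i$.
\end{proof}

\begin{remark*}
Every unbounded function $a-p$ as in Theorem~\ref{general} grows at least as fast as $t$ or as $b_1$. So the first hypothesis of that theorem holds with $W=b_1$ if $r\geq1$ and $b_1\prec t$, and with $W(t)=t$ otherwise.
\end{remark*}

\end{document}
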